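\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\V}{\mathcal V_s}
\newcommand{\cV}{\mathsf V}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\size}{size}

\title[Sparse Bounds for Vilenkin Series]{Sparse Bounds and the Carleson--Hunt Theorem for All Vilenkin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

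\begin{abstract}
We prove that the Vilenkin--Fourier series of a function in $L^p$, $p>1$, converges almost everywhere, with no restriction on the orders of the cyclic factors of the group. For bounded orders this is Gosselin's theorem of 1973. More precisely, we prove a sparse bound for the $s$-variation of the partial sums, $s>2$, with constants independent of the group. It gives the exact range $p>s'$ of $L^p$ estimates, weighted inequalities, and sparse bounds for the supremum of all multipliers of bounded $q$-variation, $q<2$. The proof rests on a decomposition of the phase plane in which the size of a tile is measured by a maximal function on a cyclic group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper proves the Carleson--Hunt theorem for every Vilenkin system, in the quantitative form of a sparse bound. Its starting point is the article of Chen, Culiuc, Di Plinio, Lacey and Ou \cite{CCDLO}, which draws sparse bounds for Walsh multipliers of Marcinkiewicz type from the exact localization of the Walsh phase plane. (The trigonometric counterpart is \cite{BCDFPV}.) Multipliers of the same kind stand in the way of an old problem on pointwise convergence, which we now describe.

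Fix integers $m_k\ge2$, for $k\in\N=\{0,1,\dots\}$, and give $G=\prod_k\Z_{m_k}$ the product of the uniform probability measures. Put $N_0=1$ and $N_{k+1}=m_kN_k$, and expand $n\in\N$ as $n=\sum_kn_kN_k$, with $0\le n_k<m_k$. With $e(t)=e^{2\pi it}$, a \emph{Vilenkin system} is given by
\[
w_n=\prod_k\gamma_k^{n_k},\qquad \gamma_k(x)=\theta_k(x_0,\dots,x_{k-1})\,e(x_k/m_k),\qquad |\theta_k|=1 .
\]
The choice $\theta_k\equiv1$ gives the characters of $G$, and if also $m_k\equiv2$, the Walsh system. Arbitrary $\theta_k$ cause no extra work. They let us include the characters of any infinite compact metrizable zero-dimensional abelian group, in Vilenkin's enumeration \cite{Vil}. The system is \emph{bounded} if $\sup_km_k<\infty$. The partial sums are
\[
S_nf=\sum_{0\le i<n}\widehat f(i)\,w_i,\qquad \widehat f(i)=\int_Gf\,\overline{w_i}.
\]

We measure their oscillation by variation norms. For a sequence $a$ on an interval of integers $\omega$, let
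\[
\var_s(a;\omega)=\sup_{\substack{j_0<\dots<j_N\\ j_i\in\omega}}\Bigl[\sum_{i=1}^N|a_{j_i}-a_{j_{i-1}}|^s\Bigr]^{1/s},
\qquad \|a\|_{V^s(\omega)}=\sup_\omega|a|+\var_s(a;\omega).
\]
We omit $\omega$ when it is the whole domain of $a$, and set $\V f(x)=\|(S_nf(x))_{n\in\N}\|_{V^s}$.

\begin{definition}[Arcs and sparse collections]
\textbf{1.} A \emph{cylinder of level $k$} is a subset of $G$ obtained by fixing $x_0,\dots,x_{k-1}$. An \emph{arc} is a set $\{x\in I: x_k\in J\}$, where $I$ is a cylinder of level $k$ and $J\subset\Z_{m_k}$ is a nonempty set of cyclically consecutive residues. In the Walsh case, the arcs are the dyadic intervals. We write
\[
\langle f\rangle_{Q,r}=\Bigl[\frac1{|Q|}\int_Q|f|^r\Bigr]^{1/r},\qquad \langle f\rangle_Q=\langle f\rangle_{Q,1}.
\]
\textbf{2.} A collection $\mathcal S$ of arcs is \emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$, for $Q\in\mathcal S$, with $|E_Q|\ge|Q|/6$.
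\end{definition}

\begin{problem}\label{pr:main}
Let $p>1$. In an arbitrary Vilenkin system, does $S_nf$ converge to $f$ almost everywhere for every $f\in L^p(G)$?
\end{problem}

After the theorems of Carleson \cite{Car} and Hunt \cite{Hunt} on the circle, Billard \cite{Bil} and Sj\"olin \cite{Sjo} treated the Walsh system, and Gosselin \cite{Gos} treated bounded systems; see also \cite{PSTW}. For unbounded systems, convergence in norm is due to Young \cite{Y76}, Schipp \cite{Sch} and Simon \cite{Sim}. Almost everywhere convergence is known for lacunary partial sums \cite{Y96}, for Fej\'er means \cite{G99}, and under an extra decay condition on the coefficients \cite{G09}. The last paper discusses Problem~\ref{pr:main}. We know of no solution in the literature, even for bounded $f$.

To see the difficulty, take $\theta_k\equiv1$. Then $f\mapsto\overline{w_n}S_n(w_nf)$ is the multiplier whose symbol, on each interval $[N_k,N_{k+1})$, is the indicator of $[(m_k-n_k)N_k,N_{k+1})$. For the Walsh system this is a martingale transform. In general it has a jump inside each interval, like the atoms from which Marcinkiewicz multipliers are built in \cite{CCDLO}. In the maximal partial sum, both the modulation and the jumps depend on the point. Moreover, a stopping time can overshoot its threshold by the unbounded factor $m_k$.

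\begin{theorem}\label{t:main}
Let $2<s<\infty$. In every Vilenkin system,
\begin{align}
\bigl\|\sup_n|S_nf|\bigr\|_p&\lesssim\|f\|_p, &&1<p<\infty,\label{e:max}\\
\|\V f\|_p&\lesssim\|f\|_p, &&s'<p<\infty.\label{e:var}
\end{align}
If $s'<r<\infty$ and $f\in L^r(G)$, there is a sparse collection $\mathcal S$ such that
\begin{equation}\label{e:sparse}
\V f\lesssim\sum_{Q\in\mathcal S}\langle f\rangle_{Q,r}\one_Q\qquad\text{almost everywhere.}
\end{equation}
The implied constants depend only on the exponents. In particular, Problem~\ref{pr:main} has a positive answer.

On the other hand, in every Vilenkin system, \eqref{e:var} fails for $1\le p\le s'$, and \eqref{e:sparse} fails for $1\le r<s'$.
\end{theorem}

On the circle and the line, \eqref{e:var} is the theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW}, and the sparse form bound is due to Di Plinio, Do and Uraltsev \cite{DDU}. For the Walsh system see Do and Lacey \cite{DL}. We use \cite{DDU} as a black box on each factor $\Z_{m_k}$, much as G\'at \cite{G09} used the Carleson--Hunt theorem. Some input of this strength is needed, since \eqref{e:max} on a single factor, uniformly in its order, already contains the trigonometric theorem.

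The main step is the decomposition in \S\ref{s:key}. As in \cite{Car,Bil}, we sort the phase plane by the size of local Fourier coefficients, using the language of tiles and trees from \cite{LT}. Two features remove the dependence on $m_k$. First, the coefficient of a tile is replaced by a maximal average of its neighbours in $\Z_{m_k}$. This controls the overshoot and preserves Bessel's inequality. Second, at each size we restrict both the input and the output of the cyclic partial sums, so that their tails are charged to the smaller of the two sizes involved. The estimate for one tree is in \S\ref{s:tree}. The $L^p$ bounds follow in \S\ref{s:Lp}, the sparse bound in \S\ref{s:sparse}, and the negative statements in \S\ref{s:lower}.

The sparse bound has consequences for weights and for multipliers of limited smoothness. Define $A_p$ by Muckenhoupt's condition over arcs. For $1\le q<2$, let
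\[
\mathcal T_qf=\sup_\mu\Bigl|\sum_n\mu(n)\widehat f(n)w_n\Bigr|,
\]
the supremum being over finitely supported sequences $\mu$ with $\|\mu\|_{V^q}\le1$.

\begin{corollary}\label{c:main}
Let $2<s<\infty$ and $1\le q<2$. In every Vilenkin system, $\mathcal T_q$ satisfies the sparse bound \eqref{e:sparse} for all $r>q$, and
\begin{align*}
\bigl\|\sup_n|S_nf|\bigr\|_{L^p(v)}&\le C\|f\|_{L^p(v)}, &&1<p<\infty,\quad v\in A_p,\\
\|\V f\|_{L^p(v)}&\le C\|f\|_{L^p(v)}, &&s'<p<\infty,\quad v\in A_{p/s'},\\
\|\mathcal T_qf\|_{L^p(v)}&\le C\|f\|_{L^p(v)}, &&q<p<\infty,\quad v\in A_{p/q}.
\end{align*}
Here $C$ depends only on the exponents and the characteristic of $v$.
\end{corollary}

For the individual operators $S_n$, the weighted theory is due to Young \cite{Y93}. We do not treat Orlicz classes near $L^1$, nor \eqref{e:sparse} at $r=s'$.

\section{Vilenkin Analysis}\label{s:2}

This section collects the notation and the known results that we use. Throughout, $2<s<\infty$. Implied constants depend only on exponents, and never on the system.

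\subsection{Variation norms}
If $\omega$ is partitioned into intervals $\omega_i$, then
\begin{equation}\label{e:concat}
\|a\|_{V^s(\omega)}^s\lesssim\sum_i\|a\|_{V^s(\omega_i)}^s,
\qquad
\sum_i\var_s(a;\omega_i)^s\le\var_s(a;\omega)^s .
\end{equation}
For the first inequality, an increment that passes from one $\omega_i$ to another is bounded by two suprema, and each $\omega_i$ is entered and left at most once. The second inequality is clear, and remains true if the intervals share endpoints.

Next, if $b_{j+1}-b_j=\mu_j(a_{j+1}-a_j)$ whenever $j,j+1\in\omega$, then
\begin{equation}\label{e:BV}
\var_s(b;\omega)\le\|\mu\|_{V^1(\omega)}\var_s(a;\omega).
\end{equation}
This is clear when $\mu$ is the indicator of a final segment of $\omega$. Any $\mu$ is a combination of such indicators, with coefficients of total modulus at most $\|\mu\|_{V^1(\omega)}$.

\subsection{Maximal functions}
Let $I_k(x)$ be the cylinder of level $k$ containing $x$. Let $\mathcal F_k$ be the $\sigma$-algebra generated by the cylinders of level $k$, and $\E_k$ its conditional expectation. Set
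\[
M_rf(x)=\sup_{Q\ni x}\langle f\rangle_{Q,r},\qquad M=M_1,
\]
the supremum being over arcs. We use the same notation on $\Z_m$, with the uniform probability measure and cyclic intervals, and on $\R$, with intervals.

Arcs of different levels are nested or disjoint. So, among three arcs with a common point, one lies in the union of the other two. Any finite family of arcs therefore has a subfamily with the same union and overlap at most two. Hence, on $G$ and on $\Z_m$,
\begin{equation}\label{e:weak}
|\{M_rf>\lambda\}|\le2\lambda^{-r}\int_{\{M_rf>\lambda\}}|f|^r .
\end{equation}
On $\Z_m$ there is a reverse inequality:
\begin{equation}\label{e:reverse}
\text{if }W=\{M_rF>\lambda\}\ne\Z_m,\text{ then }\int_W|F|^r\le2\lambda^r|W| .
\end{equation}
To see this, add to each maximal cyclic interval of $W$ an adjacent point outside $W$.

\subsection{Tiles and blocks}
The functions $w_n$, for $n<N_k$, are orthonormal and $\mathcal F_k$-measurable, so they form a basis of $L^2(\mathcal F_k)$. Also $w_{\nu+i}=w_\nu w_i$ if $\nu\in N_k\N$ and $i<N_k$. Thus
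\begin{equation}\label{e:proj}
(S_{\nu+N_k}-S_\nu)f=w_\nu\,\E_k(f\overline{w_\nu}),\qquad\nu\in N_k\N .
\end{equation}

A \emph{tile of level $k$} is a set $P=I_P\times\omega_P$, where $I_P$ is a cylinder of level $k$ and $\omega_P=[\nu,\nu+N_k)$ with $\nu\in N_k\N$. Its \emph{coefficient} is
\[
c(P)=\frac1{|I_P|}\int_{I_P}f\,\overline{w_\nu}.
\]
The wave packet $\one_{I_P}w_\nu$ is a combination of the $w_n$ with $n\in\omega_P$. So disjoint tiles have orthogonal wave packets. Write $P\le P'$ if $I_P\subset I_{P'}$ and $\omega_P\supset\omega_{P'}$. Two tiles that intersect are comparable.

A \emph{block of level $k$} is a set $B=I_B\times\omega_B$, where $I_B$ is a cylinder of level $k$ and $\omega_B=[\nu_B,\nu_B+N_{k+1})$ with $\nu_B\in N_{k+1}\N$. It is partitioned into tiles in two ways, by its \emph{rows} and by its \emph{columns}:
\begin{align*}
B^j&=I_B\times[\nu_B+jN_k,\ \nu_B+(j+1)N_k), &&0\le j<m_k,\\
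B_y&=\{x\in I_B:x_k=y\}\times\omega_B, &&y\in\Z_{m_k}.
\end{align*}
A tile $P$ satisfies $P>B_y$ if and only if $P\ge B^j$ for some $j$. Each tile of positive level is a column of exactly one block.

For a function $F$ on $\Z_m$ and $0\le j\le m$, put
\[
\widehat F(i)=\frac1m\sum_yF(y)e(-iy/m),\qquad \Pi_jF(y)=\sum_{0\le i<j}\widehat F(i)e(iy/m).
\]
To a block we attach the function $F_B(y)=c(B_y)$ on $\Z_{m_k}$. Since $\theta_k$ is constant on $I_B$, we have $c(B^j)=\overline{\theta_k}^{\,j}\widehat{F_B}(j)$.

Let $n^{(k)}=\sum_{i\ge k}n_iN_i$, and let $B_k(x,n)$ be the block of level $k$ containing $(x,n)$. Split $[0,n)$ into the intervals $[n^{(k+1)},n^{(k)})$, split each of these into $n_k$ intervals of length $N_k$, and apply \eqref{e:proj}. The result is
\begin{equation}\label{e:Sn}
S_nf(x)=\sum_{k\ge0}w_{n^{(k+1)}}(x)\;\Pi_{n_k}F_{B_k(x,n)}(x_k).
\end{equation}
The $k$th term depends only on the restriction of $f$ to $I_k(x)$.

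\subsection{Partial sums on a cyclic group}
On the real line, let $C_sh(t)$ be the $s$-variation of $\xi\mapsto\int_0^\xi\widehat h(\eta)e(t\eta)\,d\eta$ over $\xi\in\R$.

\begin{theorem}[Di Plinio, Do and Uraltsev \cite{DDU}]\label{t:DDU}
Let $s'<q<\infty$ and $v\in A_{q/s'}(\R)$. Then $C_s$ is bounded on $L^q(\R,v)$, with a bound depending only on $s$, $q$ and an upper bound for $[v]_{A_{q/s'}}$.
\end{theorem}

On $\Z_m$, set $\cV F(y)=\|(\Pi_jF(y))_{0\le j\le m}\|_{V^s}$.

\begin{lemma}\label{l:cyclic}
Let $s'<r\le q<\infty$. Uniformly in $m$ and $\lambda>0$,
\begin{equation}\label{e:cyclic}
\int_{\{M_rF\le\lambda\}}(\cV F)^q\lesssim\lambda^{q-r}\|F\|_r^r .
\end{equation}
In particular, taking $r=q$, we have $\|\cV F\|_q\lesssim\|F\|_q$ for $s'<q<\infty$.
\end{lemma}

\begin{proof}
We start on the line, with a bounded $h\in L^r(\R)$. Let $v=\max\{M_rh,\lambda\}^{r-q}$. Then $v=u^{1-q/s'}$, where
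\[
u=\max\{M_rh,\lambda\}^{\beta},\qquad\beta=s'\,\frac{q-r}{q-s'}<r .
\]
By the theorem of Coifman and Rochberg \cite{CR}, $[u]_{A_1}\lesssim1$, and so $[v]_{A_{q/s'}}\lesssim1$. Since $|h|^qv\le|h|^r$, Theorem~\ref{t:DDU} gives
\begin{equation}\label{e:line}
\int_{\{M_rh\le\lambda\}}(C_sh)^q\lesssim\lambda^{q-r}\|h\|_r^r .
\end{equation}

Now extend $F$ periodically to $\Z$. Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $[0,1]$ and with $\widehat\chi$ supported in $(-\frac12,\frac12)$. Put
\[
h(t)=\chi(t/m)\sum_{z\in\Z}F(z)\one_{[z,z+1/2)}(t),\qquad\mu(\xi)=\int_0^{1/2}e(-\xi u)\,du .
\]
The Fourier projection of $h$ to the interval $[(a-\frac12)/m,(b-\frac12)/m]$, for integers $a<b$, is
\[
\chi(t/m)\sum_{a\le i<b}\widehat F(i)\,\mu(i/m)\,e(it/m).
\]
Let $t=y+u$, with $y\in\{0,\dots,m-1\}$ and $0\le u<1$. The function $\mu$ does not vanish on $[0,1]$. So the sequence $[\mu(i/m)e(iu/m)]^{-1}$, for $0\le i<m$, has $V^1$ norm $\lesssim1$. By \eqref{e:BV}, $\cV F(y)\lesssim C_sh(t)$. We also have $M_rh(t)\lesssim M_rF(y)$ and $\|h\|_r^r\lesssim m\|F\|_r^r$. So \eqref{e:cyclic} follows from \eqref{e:line}.
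\end{proof}

\subsection{A martingale inequality}
Let $d_k$ be finitely many martingale differences, with $\E_kd_k=0$. The inequalities of L\'epingle \cite{Lep} and Burkholder \cite[Theorem 21.1]{Bur} give, with constants independent of the filtration,
\begin{equation}\label{e:LB}
\int\Bigl\|\Bigl(\sum_{i<k}d_i\Bigr)_k\Bigr\|_{V^s}^s
\lesssim\int\Bigl|\sum_kd_k\Bigr|^s
\lesssim\int\Bigl[\sum_k\E_k|d_k|^2\Bigr]^{s/2}+\sum_k\int|d_k|^s .
\end{equation}

\begin{lemma}\label{l:mart}
Let $I$ be a cylinder of level $l$, and $\rho>0$. For $l\le k<K$, let $\alpha_k\ge0$ be $\mathcal F_k$-measurable and let $u_k$ be $\mathcal F_{k+1}$-measurable, all supported on $I$. Suppose that
\begin{gather}
\E_i\sum_{k\ge i}\alpha_k\lesssim\rho^2,\qquad i\ge l,\label{e:carleson}\\
|\E_ku_k|\lesssim\alpha_k/\rho,\qquad\E_k|u_k|^q\lesssim\rho^{q-2}\alpha_k\quad\text{for }q\in\{2,s\}.\label{e:incr}
\end{gather}
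Then $\displaystyle\int\Bigl\|\Bigl(\sum_{l\le i<k}u_i\Bigr)_{l\le k\le K}\Bigr\|_{V^s}^s\lesssim\rho^s|I|$.
\end{lemma}

\begin{proof}
Let $A=\sum_k\alpha_k$. Expand $A^N$, order the indices, and use \eqref{e:carleson} repeatedly on the largest one. This gives $\int A^N\le N!\,(C\rho^2)^N|I|$ for all $N\ge1$. Now write $u_k=d_k+\E_ku_k$. The terms $\E_ku_k$ contribute $\lesssim A/\rho$ to the $V^s$ norm. By \eqref{e:LB} and \eqref{e:incr}, the integral is therefore at most a constant times
\[
\int\bigl(A^{s/2}+\rho^{s-2}A+\rho^{-s}A^s\bigr)\lesssim\rho^s|I| .\qedhere
\]
\end{proof}

\section{The Key Decomposition}\label{s:key}

All of our positive results come from the following inequality.

\begin{proposition}\label{p:key}
Let $1<r\le2$ and $r'<s<\infty$. For $f\in L^2(G)$ and $\lambda>0$,
\begin{equation}\label{e:key}
\int_{\{M_rf\le\lambda\}}(\V f)^s\lesssim\lambda^{s-2}\|f\|_2^2 .
\end{equation}
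\end{proposition}

By monotone convergence, it is enough to take the variation over $n<N_K$, with bounds independent of $K$. In this section and the next, we use only the finitely many tiles and blocks contained in $G\times[0,N_K)$.

\subsection{Size}
Define the \emph{amplitude} of a tile by $a(P)=|c(P)|$ if $P$ has level zero, and by
\[
a(B_y)=M_rF_B(y)
\]
for the columns of a block $B$. Set
\[
\size(P)=\max_{P'\ge P}a(P'),\qquad\size(B)=\max_j\size(B^j).
\]
By the description of the tiles above a column,
\begin{equation}\label{e:sizecol}
\size(B_y)=\max\{\size(B),\,M_rF_B(y)\}.
\end{equation}
Jensen's inequality gives $a(P)\le\inf_{I_P}M_rf$. Hence
\begin{equation}\label{e:sizeM}
|c(P)|\le\size(P)\le\inf_{I_P}M_rf .
\end{equation}

For $\rho>0$, let $\mathbf T_\rho$ be the set of maximal tiles among those of amplitude greater than $\rho$. We call them \emph{tops}. They are pairwise disjoint, and $\size(P)>\rho$ if and only if $P\le\tau$ for some top $\tau$. For a block $B$, let
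\[
U_\rho(B)=\{y:\size(B_y)>\rho\}.
\]
The column $B_y$ is a top if and only if $\size(B)\le\rho$ and $y\in U_\rho(B)$.

\begin{lemma}\label{l:tops}
We have $\sum_{\tau\in\mathbf T_\rho}|I_\tau|\le4\rho^{-2}\|f\|_2^2$.
\end{lemma}

\begin{proof}
Let $\size(B)\le\rho$, so that $U=U_\rho(B)=\{M_rF_B>\rho\}$. By \eqref{e:weak} and H\"older's inequality, $|U|\le4\rho^{-2}\int_U|F_B|^2$. Multiplying by $|I_B|$, we get
\[
\sum_\tau|I_\tau|\le4\rho^{-2}\sum_\tau|c(\tau)|^2|I_\tau|,
\]
with both sums over the tops that are columns of $B$. The same inequality holds for each top of level zero. Add these inequalities and use Bessel's inequality.
\end{proof}

\subsection{Layers}
For a block $B$ of level $k$, write $U=U_\rho(B)$ and $W=U_{2\rho}(B)\subset U$. For $0\le j<m_k$, define a function on $\Z_{m_k}$ by
\begin{equation}\label{e:D}
\begin{split}
D_{B,j}^\rho&=\one_U\Pi_j(\one_UF_B)-\one_W\Pi_j(\one_WF_B)\\
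&=\one_U\Pi_j(\one_{U\setminus W}F_B)+\one_{U\setminus W}\Pi_j(\one_WF_B).
\end{split}
\end{equation}
The \emph{layer of size $\rho$} is
\[
\Delta^\rho(x,n)=\sum_B\phi_B^\rho(x,n),\qquad
\phi_B^\rho(x,n)=\one_B(x,n)\,w_{\nu_B}(x)\,D^\rho_{B,n_k}(x_k),
\]
where $k$ is the level of $B$.

The first line of \eqref{e:D} telescopes as $\rho$ runs over $\lambda/2,\lambda/4,\dots$. If $F_B\not\equiv0$, then $M_rF_B>0$ everywhere, so $U_\rho(B)=\Z_{m_k}$ for small $\rho$. If $x\in I_B$ and $M_rf(x)\le\lambda$, then $x_k\notin U_\lambda(B)$, by \eqref{e:sizeM}. So \eqref{e:Sn} becomes
\begin{equation}\label{e:layers}
S_nf(x)=\sum_{i\ge1}\Delta^{2^{-i}\lambda}(x,n)\qquad\text{whenever }M_rf(x)\le\lambda .
\end{equation}
We shall prove that
\begin{equation}\label{e:layer}
\int_G\|\Delta^\rho(x,\cdot)\|_{V^s}^s\,dx\lesssim\rho^s\sum_{\tau\in\mathbf T_\rho}|I_\tau| .
\end{equation}
By Lemma~\ref{l:tops}, the right side is $\lesssim\rho^{s-2}\|f\|_2^2$. Since $s>2$, Proposition~\ref{p:key} then follows from \eqref{e:layers} and the triangle inequality in $L^s$.

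Fix $\rho$, and drop it from $D_{B,j}$ and $\phi_B$. If $W=\Z_{m_k}$, then $\phi_B=0$, and we discard $B$. For the remaining blocks, \eqref{e:sizecol} shows that
\begin{equation}\label{e:remaining}
\size(B)\le2\rho,\qquad W=\{M_rF_B>2\rho\},\qquad |F_B|\le2\rho\ \text{ off }W .
\end{equation}
Since $W\ne\Z_{m_k}$, we can use \eqref{e:reverse}, and then Lemma~\ref{l:cyclic}, to get
\begin{equation}\label{e:overshoot}
\|\one_WF_B\|_r^r\lesssim\rho^r|W|,\qquad
\int_{W^c}\cV(\one_WF_B)^q\lesssim\rho^q|W|\quad\text{for }q\in\{2,s\}.
\end{equation}
Call a remaining block a \emph{boundary block} if $\size(B)\le\rho$, and an \emph{interior block} if $\size(B)>\rho$. We prove \eqref{e:layer} separately for the two kinds.

\subsection{Boundary blocks}
If $B$ is a boundary block and $\phi_B(x,\cdot)\ne0$, then $x\in I_B$ and $x_k\in U$. So $B_{x_k}$ is a top. For fixed $x$, the frequency intervals of these blocks are therefore pairwise disjoint. By \eqref{e:concat} and the second line of \eqref{e:D}, the boundary blocks contribute to \eqref{e:layer} at most a constant times
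\[
\sum_B|I_B|\Bigl[\int\cV(\one_{U\setminus W}F_B)^s+\int_{W^c}\cV(\one_WF_B)^s\Bigr].
\]
By Lemma~\ref{l:cyclic}, \eqref{e:remaining} and \eqref{e:overshoot}, this is
\[
\lesssim\rho^s\sum_B|I_B|\,|U_\rho(B)|\le\rho^s\sum_{\tau\in\mathbf T_\rho}|I_\tau| .
\]

\subsection{Interior blocks}
These form trees. Let $\tau$ be a top of level $l$, let $\xi$ be the left endpoint of $\omega_\tau$, and let $x\in I_\tau$. Consider the blocks $B_k=B_k(x,\xi)$, for $l\le k<K$. Each has a row $\le\tau$, so each has size greater than $\rho$.

Suppose that $B_k$ is interior and $l\le i<k$. The column $(B_i)_{x_i}$ is $\ge$ the row $(B_k)^{\xi_k}$, so it has size at most $2\rho$. Hence $x_i\notin U_{2\rho}(B_i)$, and $B_i$ is interior as well. It follows that there is a number $\kappa(x)\in[l,K]$ such that
\begin{equation}\label{e:kappa}
B_k\text{ is interior}\iff k<\kappa(x),\qquad\text{and}\qquad x_k\notin U_{2\rho}(B_k)\ \text{ if }k<\kappa(x)-1 .
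\end{equation}
Define, on $I_\tau$,
\[
\Lambda_\tau(x)=\max_{l\le b\le\kappa(x)}\Bigl\|\sum_{l\le k<b}\phi_{B_k}(x,\cdot)\Bigr\|_{V^s}.
\]
The next lemma is proved in \S\ref{s:tree}.

\begin{lemma}\label{l:tree}
For every top $\tau$, we have $\int_{I_\tau}\Lambda_\tau^s\lesssim\rho^s|I_\tau|$.
\end{lemma}

Fix $x$. Let $\tau_1,\dots,\tau_N$ be the tops whose cylinders contain $x$, ordered so that their left endpoints satisfy $\xi^1<\dots<\xi^N$. Let $B$ be an interior block of level $k$ with $x\in I_B$. Some row of $B$ is $\le$ a top, so $\omega_B$ contains at least one $\xi^i$. Moreover, whenever $\xi^i\in\omega_B$, the level of $\tau_i$ is at most $k$. Otherwise $\tau_i$ would lie strictly below every row of $B$, hence strictly below another top. So $B$ is one of the blocks that appear in $\Lambda_{\tau_i}(x)$.

If $\omega_B$ meets $[\xi^i,\xi^{i+1})$, then, being an interval, it contains $\xi^i$ or $\xi^{i+1}$. The interior blocks containing $(x,\xi^i)$ form the whole sequence \eqref{e:kappa} for $\tau_i$. Those containing $(x,\xi^{i+1})$ but not $(x,\xi^i)$ form an initial segment of the sequence for $\tau_{i+1}$. Therefore
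\[
\Bigl\|\sum_{B\text{ interior}}\phi_B(x,\cdot)\Bigr\|_{V^s([\xi^i,\xi^{i+1}))}\le\Lambda_{\tau_i}(x)+\Lambda_{\tau_{i+1}}(x).
\]
On $[0,\xi^1)$ and on $[\xi^N,N_K)$ the same holds with a single term. By \eqref{e:concat},
\[
\Bigl\|\sum_{B\text{ interior}}\phi_B(x,\cdot)\Bigr\|_{V^s}^s\lesssim\sum_{\tau\in\mathbf T_\rho}\one_{I_\tau}(x)\Lambda_\tau(x)^s .
\]
Integrating and using Lemma~\ref{l:tree}, we obtain \eqref{e:layer}.

\section{The Tree Estimate}\label{s:tree}

We prove Lemma~\ref{l:tree}, separating the overshoot of a stopped martingale in the spirit of Gundy's decomposition \cite{Gun}. Keep the notation $\tau,l,\xi,\kappa,B_k$. On $I_\tau\cap\{k<\kappa\}$ write
\[
F_k=F_{B_k},\qquad W_k=U_{2\rho}(B_k),\qquad\omega_k=\omega_{B_k},
\]
and put $\omega_{l-1}=\omega_\tau$. These objects, and the event $\{k<\kappa\}$, depend on $x$ only through $x_0,\dots,x_{k-1}$. Norms and integrals of functions of $y$ are taken over $\Z_{m_k}$.

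\subsection{Splitting one block}
Let $e_k(y)=e(\xi_ky/m_k)$, and set
\[
c_k=\widehat{F_k}(\xi_k),\qquad H_k=\one_{W_k}F_k,\qquad\Gamma_k=F_k-H_k-c_ke_k .
\]
By \eqref{e:sizeM} and \eqref{e:remaining}, we have $|c_k|\le2\rho$ and $|\Gamma_k|\le4\rho$. By \eqref{e:overshoot} and H\"older's inequality, $\|H_k\|_1\lesssim\rho|W_k|$. An interior block has $U=\Z_{m_k}$, so \eqref{e:D} reads
\begin{equation}\label{e:DR}
D_{B_k,j}=\one_{\{j>\xi_k\}}c_ke_k+R_{k,j},\qquad R_{k,j}=\Pi_j\Gamma_k+\one_{W_k^c}\Pi_jH_k .
\end{equation}
Put
\[
R_k^*(y)=\|(R_{k,j}(y))_j\|_{V^s},\qquad\alpha_k=\|\Gamma_k\|_2^2+\rho^2|W_k|,
\]
with $\alpha_k=0$ outside $I_\tau\cap\{k<\kappa\}$. Lemma~\ref{l:cyclic} and \eqref{e:overshoot} give
\begin{equation}\label{e:moments}
\|\Gamma_k\|_q^q+\|R_k^*\|_q^q\lesssim\rho^{q-2}\alpha_k,\qquad q\in\{2,s\}.
\end{equation}

We also need the components of $\Gamma_k$ and $R_{k,\xi_k}$ along $e_k$. The function $F_k-c_ke_k$ and the range of $\Pi_{\xi_k}$ are orthogonal to $e_k$. Thus
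\begin{equation}\label{e:means}
\begin{split}
\Bigl|\int\Gamma_k\overline{e_k}\Bigr|+\Bigl|\int R_{k,\xi_k}\overline{e_k}\Bigr|
&=\Bigl|\int H_k\overline{e_k}\Bigr|+\Bigl|\int_{W_k}\Pi_{\xi_k}H_k\cdot\overline{e_k}\Bigr|\\
&\lesssim|W_k|^{1/r'}\|H_k\|_r\lesssim\rho|W_k|\le\alpha_k/\rho .
\end{split}
\end{equation}
Here we used that $\Pi_{\xi_k}$ is bounded on $L^r$, by Lemma~\ref{l:cyclic}.

\subsection{The Carleson condition}
We show that the $\alpha_k$ satisfy \eqref{e:carleson}. Consider the martingale $X_k=\E_k(f\overline{w_\xi})$ and the unimodular functions $\eta_k=\overline{w_\xi}\,w_{\xi^{(k+1)}}$. The function $\eta_k$ is the product of $\overline{e_k(x_k)}$ and an $\mathcal F_k$-measurable function. So, on $I_\tau\cap\{k<\kappa\}$,
\begin{equation}\label{e:X}
X_{k+1}=\eta_kF_k(x_k),\qquad X_k=\eta_kc_ke_k(x_k).
\end{equation}
In particular $|X_k|\le2\rho$ there. If moreover $x_k\notin W_k$, then
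\begin{equation}\label{e:dX}
|X_{k+1}|\le2\rho,\qquad X_{k+1}-X_k=\eta_k\Gamma_k(x_k).
\end{equation}

Fix $i\ge l$ and work on $I_\tau\cap\{i<\kappa\}$; elsewhere the sum in \eqref{e:carleson} vanishes. By \eqref{e:kappa}, we have $x_k\in W_k$ for at most one $k<\kappa$. Hence
\begin{equation}\label{e:sumW}
\E_i\sum_{i\le k<\kappa}|W_k|=\E_i\sum_{i\le k<\kappa}\one_{W_k}(x_k)\le1 .
\end{equation}
By \eqref{e:X}, $|X_\kappa|\le2\rho+\sum_{i\le k<\kappa}|H_k(x_k)|$. Since $\|H_k\|_1\lesssim\rho|W_k|$, it follows that $\E_i|X_\kappa|\lesssim\rho$.

Let $\Phi(z)=|z|^2$ for $|z|\le2\rho$, and $\Phi(z)=4\rho|z|-4\rho^2$ otherwise. This function is convex and $C^1$ on $\mathbb C$, and $0\le\Phi(z)\le4\rho|z|$. For $|c|\le2\rho$,
\[
\Phi(z)-\Phi(c)-2\operatorname{Re}\,\overline c(z-c)\ge|z-c|^2\one_{\{|z|\le2\rho\}} .
\]
Take $c=X_k$ and $z=X_{k+1}$, apply $\E_k$, and use \eqref{e:dX}. On $\{k<\kappa\}$ we obtain
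\[
\|\one_{W_k^c}\Gamma_k\|_2^2\le\E_k\Phi(X_{k+1})-\Phi(X_k).
\]
Since $\kappa$ is a stopping time, the sum telescopes:
\[
\E_i\sum_{i\le k<\kappa}\|\one_{W_k^c}\Gamma_k\|_2^2\le\E_i\Phi(X_\kappa)\le4\rho\,\E_i|X_\kappa|\lesssim\rho^2 .
\]
Finally, $\|\one_{W_k}\Gamma_k\|_2^2\le4\rho^2|W_k|$. Together with \eqref{e:sumW}, this proves \eqref{e:carleson}.

\subsection{The variation along the tree}
On $I_\tau\cap\{k<\kappa\}$ define
\[
u_k=\eta_k\Gamma_k(x_k),\qquad u_k'=\eta_kR_{k,\xi_k}(x_k),
\]
and set both equal to zero elsewhere. By \eqref{e:moments} and \eqref{e:means}, both sequences satisfy \eqref{e:incr}. Let $Y$ and $Y'$ be the $V^s$ norms of their partial sums. Lemma~\ref{l:mart} gives $\int Y^s+\int Y'^s\lesssim\rho^s|I_\tau|$.

The intervals $\omega_{l-1}\subset\omega_l\subset\cdots$ are nested, and $n_k=\xi_k$ for $n\in\omega_{k-1}$. Let $\omega_k^+$ be the part of $\omega_k$ to the right of $\omega_{k-1}$; it is the set of $n\in\omega_k$ with $n_k>\xi_k$. By \eqref{e:DR} and \eqref{e:X},
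\[
\overline{w_\xi(x)}\,\phi_{B_k}(x,n)
=X_k\one_{\omega_k^+}(n)+u_k'\one_{\omega_k}(n)
+\eta_k\,(R_{k,n_k}-R_{k,\xi_k})(x_k)\,\one_{\omega_k\setminus\omega_{k-1}}(n).
\]
Sum over $l\le k<b$, where $b\le\kappa(x)$, and estimate the $V^s$ norm in $n$ of each of the three sums.

As $n$ increases, the first sum runs through $0$, then a subsequence of $X_l,\dots,X_{b-1}$, then $0$. By \eqref{e:kappa} and \eqref{e:dX}, $X_k=X_l+\sum_{l\le i<k}u_i$ for $k<\kappa$. So its norm is $\lesssim\rho+Y$.

The second sum is a tail $\sum_{k(n)\le k<b}u_k'$, where $k(n)$ is monotone on each side of $\xi$. So its norm is $\lesssim Y'$.

The terms of the third sum have pairwise disjoint supports, each a union of two intervals, and \eqref{e:concat} applies. Altogether,
\[
\Lambda_\tau(x)^s\lesssim\rho^s+Y(x)^s+Y'(x)^s+\sum_{l\le k<\kappa}R_k^*(x_k)^s .
\]
By \eqref{e:moments} and \eqref{e:carleson}, the last sum has integral $\lesssim\rho^{s-2}\int\sum_k\alpha_k\lesssim\rho^s|I_\tau|$. This proves Lemma~\ref{l:tree}, and with it Proposition~\ref{p:key}.

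\section{The Maximal and Variational Bounds}\label{s:Lp}

Here we prove \eqref{e:max}, and \eqref{e:var} for $s'<p<s$. By \eqref{e:weak} and \eqref{e:key}, whenever $1<r\le2$ and $s>r'$,
\begin{equation}\label{e:dist}
|\{\V f>t\}|\lesssim\lambda^{-r}\|f\|_r^r+t^{-s}\lambda^{s-2}\|f\|_2^2,\qquad t,\lambda>0 .
\end{equation}

Taking $r=2$ and $\lambda=t$ shows that $\V$ is of weak type $(2,2)$ for all $s>2$. If $|f|\le\one_E$, then \eqref{e:key} with $\lambda=1$ gives $\|\V f\|_s^s\lesssim|E|$. By the Marcinkiewicz theorem for restricted weak types,
\begin{equation}\label{e:near2}
\|\V f\|_p\lesssim\|f\|_p,\qquad2<p<s .
\end{equation}

Next let $|f|\le\one_E$ and $t\le1$, and choose $\lambda$ in \eqref{e:dist} so that $\lambda^{s-2+r}=t^s$. Then
\[
|\{\V f>t\}|\lesssim t^{-p}|E|,\qquad p=\frac{rs}{s-2+r}\le2 .
\]
For $t>1$ the same bound follows from the weak type $(2,2)$. This exponent $p$ is as close to $1$ as we like, if $r$ is close to $1$ and $s$ is large. Since $\sup_n|S_nf|\le\V f$ for every $s$, interpolation with \eqref{e:near2} proves \eqref{e:max}.

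Almost everywhere convergence follows, because it holds for finite combinations of the $w_n$, and these are dense in $L^p$.

Finally, fix measurable functions $0\le j_0(x)\le\dots\le j_N(x)<N_K$, and consider the linear map
\[
f\mapsto\bigl(S_{j_i(x)}f(x)-S_{j_{i-1}(x)}f(x)\bigr)_{1\le i\le N}.
\]
It maps $L^{p_0}$ to $L^{p_0}(\ell^{s_0})$ for $2<p_0<s_0$, by \eqref{e:near2}. It maps $L^{p_1}$ to $L^{p_1}(\ell^\infty)$ for $1<p_1<\infty$, by \eqref{e:max}. The bounds do not depend on $K$, $N$ or the $j_i$. For $s>s_0$, the Riesz--Thorin theorem for mixed norms gives a bound from $L^p$ to $L^p(\ell^s)$, where
\[
\frac1p=\frac\vartheta{p_0}+\frac{1-\vartheta}{p_1},\qquad\vartheta=\frac{s_0}s .
\]
With $p_0$ and $s_0$ close to $2$, and $p_1$ free, we reach every $p\in(s',s)$. This proves \eqref{e:var} in that range.

\section{Sparse Bounds for the Variation}\label{s:sparse}

We prove \eqref{e:sparse} by Lerner's method \cite{Ler}. Since averages increase with $r$, we may assume that $s'<r<s$. Then $\V$ is bounded on $L^r$.

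For each cylinder $I$ of level $k$, cut $\{0,\dots,m_k-1\}$ into two intervals whose cardinalities differ by at most one. Repeat until single residues are reached. The resulting arcs, over all $I$, form a binary tree $\mathcal D$ with root $G$. Each arc has at least a third of the measure of its parent.

Every $Q\in\mathcal D$ is uniquely of the form $\{x\in I:x_k\in J\}$, with $I$ of level $k$ and $L=\#J\ge2$. Let $J^*$ be the set of residues within cyclic distance $L$ of $J$, and let $Q^*=\{x\in I:x_k\in J^*\}$. Then $|Q^*|\le3|Q|$, and $Q_1\subset Q_2$ implies $Q_1^*\subset Q_2^*$.

\begin{lemma}\label{l:cotlar}
For $f\in L^r$ and $Q\in\mathcal D$,
\[
\sup_Q\V(f\one_{G\setminus Q^*})\lesssim\inf_Q\bigl[M(\V f)+M_rf\bigr].
\]
\end{lemma}

\begin{proof}
Let $I,k,J,L$ be as above, and put $m=m_k$. Write $f\one_{G\setminus Q^*}=f_1+f_2$, where $f_1=f\one_{G\setminus I}$ and $f_2=f\one_{I\setminus Q^*}$.

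\emph{The function $f_1$.} For $x\in I$, only levels below $k$ contribute to \eqref{e:Sn}. So $S_nf_1(x)=w_{n^{(k)}}(x)\beta_n$, where $\beta_n$ does not depend on $x\in I$ and vanishes for $n\in N_k\N$. By \eqref{e:concat},
\[
\V f_1(x)^s\simeq\sum_{\nu\in N_k\N}\var_s(\beta;[\nu,\nu+N_k))^s,\qquad x\in I .
\]
Thus $\V f_1$ is comparable to a constant on $I$. Using the $L^r$ bound for $\V$,
\begin{equation}\label{e:f1}
\sup_I\V f_1\lesssim\langle\V f\rangle_I+\langle\V(f\one_I)\rangle_I\lesssim\langle\V f\rangle_I+\langle f\rangle_{I,r}.
\end{equation}

\emph{The function $f_2$.} We may assume $J^*\ne\Z_m$. For $\nu\in N_{k+1}\N$, let $F_\nu$ be the function attached to $f_2$ and the block $I\times[\nu,\nu+N_{k+1})$. It vanishes on $J^*$. For $x\in Q$, \eqref{e:Sn} gives
\[
S_{\nu+jN_k}f_2(x)=w_\nu(x)\,\Pi_jF_\nu(x_k),\qquad0\le j\le m,
\]
where both sides vanish for $j=0$ and for $j=m$. Between consecutive multiples of $N_k$, the sequence $S_nf_2(x)$ is affine in $n$, because $w_i$ is constant on $I$ for $i<N_k$. An affine interpolant is an average of monotone reparametrizations of the sequence it interpolates, so it has no larger $V^s$ norm. By \eqref{e:concat},
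\begin{equation}\label{e:f2}
\V f_2(x)^s\simeq\sum_\nu\cV F_\nu(x_k)^s,\qquad x\in Q .
\end{equation}

Let $|y-z|$ denote cyclic distance. We claim that if $F$ vanishes on $J^*$ and $y,y'\in J$, then
\begin{equation}\label{e:claim}
\cV F(y)\lesssim\cV F(y')+\mathsf EF(y),\qquad
\mathsf EF(y)=\Bigl[\sum_{|y-z|>L}\frac{L^{2s'-1}}{|y-z|^{2s'}}|F(z)|^{s'}\Bigr]^{1/s'} .
\end{equation}
Consider the $m$-periodic sequence
\[
A_y(j)=\frac1m\sum_{z\notin J^*}F(z)\frac{e(j(y-z)/m)}{e((y-z)/m)-1}.
\]
Its increments are $\widehat F(j)e(jy/m)$, so $\Pi_jF(y)=A_y(j)-A_y(0)$. Let $R=\lfloor m/L\rfloor$, and let $\widetilde A(a)$ be the average of $A_y$ over $[a,a+R)$. Summing the geometric series, we find
\[
\widetilde A(a)=\sum_{z\notin J^*}\varphi(z)e(a(y-z)/m),\qquad|\varphi(z)|\lesssim\frac{L\,|F(z)|}{|y-z|^2}.
\]
The Hausdorff--Young inequality on $\Z_m$ yields
\[
\frac1R\sum_{a\in\Z_m}|\widetilde A(a)|^s\lesssim L\|\varphi\|_{\ell^{s'}}^s\lesssim\mathsf EF(y)^s .
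\]
For $0\le b\le m/R$, let $\Omega_b=[bR,(b+1)R)$ and $\Omega_b'=[bR,(b+2)R)\subset[0,2m]$. The sequence $e(j(y-y')/m)$ has $V^1$ norm $\lesssim1$ on $\Omega_b'$. So, by \eqref{e:BV}, for every $a\in\Omega_b$,
\[
\|A_y\|_{V^s(\Omega_b)}\le2\var_s(A_y;\Omega_b')+|\widetilde A(a)|\lesssim\var_s(A_{y'};\Omega_b')+|\widetilde A(a)| .
\]
Raise this to the power $s$, average over $a\in\Omega_b$, and sum over $b$. Since $\var_s(A_{y'};[0,2m])\lesssim\cV F(y')$, the claim follows from \eqref{e:concat}.

On the cylinder $I_z=\{x\in I:x_k=z\}$, the functions $w_\nu$, for $\nu\in N_{k+1}\N$, are orthogonal and unimodular. So $\|(F_\nu(z))_\nu\|_{\ell^s}\le\langle f\rangle_{I_z,s'}$, by Hausdorff--Young again. Apply Minkowski's inequality, which is available since $s\ge s'$, and split the sum over $z$ dyadically in $|y-z|/L$. This gives
\[
\Bigl[\sum_\nu\mathsf EF_\nu(y)^s\Bigr]^{1/s}\lesssim\inf_QM_{s'}f\le\inf_QM_rf .
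\]
By \eqref{e:f2} and \eqref{e:claim}, for all $x,x'\in Q$,
\[
\V f_2(x)\lesssim\V f_2(x')+\inf_QM_rf .
\]
Average over $x'\in Q$, and write $f_2=f-f_1-f\one_{Q^*}$. The lemma follows from \eqref{e:f1} and the $L^r$ bound for $\V$.
\end{proof}

\begin{proof}[Proof of \eqref{e:sparse}]
It is enough to carry out one step of a recursion. Fix $Q_0\in\mathcal D$, let $f_0=f\one_{Q_0^*}$, and set
\[
E=\bigl\{x\in Q_0:\V f_0+M(\V f_0)+M_rf_0>C\langle f\rangle_{Q_0^*,r}\bigr\}.
\]
All three operators are of weak type $(r,r)$. So $|E|\le|Q_0|/12$ for large $C$.

Let $\mathcal I$ consist of the maximal $Q\in\mathcal D$ with $Q\subset Q_0$ and $|E\cap Q|>|Q|/6$. These arcs cover almost all of $E$, and their total measure is at most $|Q_0|/2$. By maximality, $|E\cap Q|\le|Q|/2$, so each of them contains a point outside $E$. Lemma~\ref{l:cotlar}, applied to $f_0$, then gives
\[
\one_{Q_0}\V(f\one_{Q_0^*})\le C'\langle f\rangle_{Q_0^*,r}\one_{Q_0}+\sum_{Q\in\mathcal I}\one_Q\V(f\one_{Q^*})\qquad\text{almost everywhere.}
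\]
Iterate, starting from $Q_0=G$. After $N$ steps, the remainder is supported on a set of measure at most $2^{-N}$. Each selected $Q$ keeps a subset of measure at least $|Q|/2\ge|Q^*|/6$, and these subsets are pairwise disjoint. So the arcs $Q^*$ form a sparse collection, in which no arc is repeated more than six times.
\end{proof}

For any sparse collection,
\begin{equation}\label{e:form}
\sum_{Q\in\mathcal S}|Q|\langle f\rangle_{Q,r}\langle g\rangle_Q\le6\int_GM_rf\cdot Mg .
\end{equation}
Taking $s'<r<p$ and $g\in L^{p'}$, we obtain \eqref{e:var} for all $p>s'$.

\section{Proof of Corollary \ref{c:main}}

\subsection{Proof of the multiplier bound}
Given $r>q$, choose $s$ with $q<s'<\min\{r,2\}$. Then $1/q+1/s>1$, and L.~C.~Young's inequality \cite{LCY} states that
\[
\Bigl|\sum_n\mu(n)(a_{n+1}-a_n)\Bigr|\lesssim\|\mu\|_{V^q}\|a\|_{V^s}
\]
for finitely supported $\mu$. With $a_n=S_nf(x)$, this gives $\mathcal T_qf\lesssim\V f$, and \eqref{e:sparse} applies.

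\subsection{Proof of the weighted bounds}
For $x\ne y$, let $d(x,y)$ be the least measure of an arc containing both points. The union of two intersecting arcs is an arc, so $d$ is a metric. A ball of radius $\delta\le1$ is an arc, of measure between $\delta/2$ and $2\delta$. An arc $Q$ lies in the ball of radius $2|Q|$ about any of its points. Thus $G$ is a space of homogeneous type with absolute constants, and arcs and balls define the same classes $A_p$. In such a space, $M$ is bounded on $L^p(v)$ for $v\in A_p$, and $v\in A_p$ implies $v\in A_{p-\varepsilon}$. The bounds and $\varepsilon$ depend only on $p$ and $[v]_{A_p}$; see \cite{HPR}.

Let $v\in A_{p/s'}$. Choose $r\in(s',p)$ with $v\in A_{p/r}$. Then $L^p(v)\subset L^r$, the operator $M_r$ is bounded on $L^p(v)$, and $M$ is bounded on $L^{p'}(v^{1-p'})$. The bound for $\V$ follows from \eqref{e:sparse}, \eqref{e:form} and duality. The same argument applies to $\mathcal T_q$, with some $r>q$. It applies to $\sup_n|S_nf|$ with some $r>1$ and $s>\max\{2,r'\}$.

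\section{Proof of the Lower Bounds}\label{s:lower}

We prove the last assertion of Theorem~\ref{t:main}. Let $f=N_K\one_{I_K(0)}$, so that $\|f\|_p=N_K^{1/p'}$ and $|\widehat f(n)|=1$ for $n<N_K$. Then $\V f\ge N_K^{1/s}$ everywhere. Letting $K\to\infty$ rules out $p<s'$.

For $p=s'$, fix $k<K$ and a point $x\in I_k(0)$ with $x_k=1$. Then $f$ vanishes on $I_{k+1}(x)$. For $\nu\in N_{k+1}\N$ with $\nu<N_K$, \eqref{e:Sn} gives
\[
|S_{\nu+jN_k}f(x)|=N_k\Bigl|\sum_{0\le i<j}e(i/m_k)\Bigr|,\qquad0\le j<m_k .
\]
This is $0$ for $j=0$, and $\gtrsim N_{k+1}$ for $j=\lfloor m_k/2\rfloor$. There are $N_K/N_{k+1}$ choices of $\nu$. So $\V f\gtrsim N_K^{1/s}N_{k+1}^{1/s'}$ on a set of measure $1/N_{k+1}$. These sets are disjoint for different $k$, and hence
\[
\|\V f\|_{s'}^{s'}\gtrsim K\,N_K^{s'/s}=K\|f\|_{s'}^{s'} .
\]
Thus \eqref{e:var} fails at $p=s'$. By \eqref{e:form}, the sparse bound \eqref{e:sparse} with $r<s'$ would imply \eqref{e:var} at $p=s'$, so it fails too. \qed

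\end{document}
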